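\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title[The Krein--Milman and Radon--Nikod\'ym properties]{The Krein--Milman and Radon--Nikod\'ym properties in $L_1$, von Neumann preduals, and spaces with cyclic dilations}
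\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Whether the Krein--Milman property implies the Radon--Nikod\'ym property is a long-standing problem in the theory of vector measures. We prove the implication for every closed bounded convex subset of a weakly sequentially complete Banach lattice or of the predual of a von Neumann algebra. We also prove it for every Banach space carrying an operator-valued measure with a cyclic dilation or, more generally, a dilation with the localization property. In particular, the two properties are equivalent for all subspaces of $L_1$ and all complemented subspaces of Banach lattices. The proof constructs a martingale whose different branches have bounded mutual energy, so that their singular parts cannot cancel. We then characterize the Radon--Nikod\'ym property of a separable space by a compactness condition on any of its operator-valued measures with a cyclic dilation. As a consequence, a separable complemented subspace of a Banach lattice has this property if and only if it is complemented in a separable dual space.
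\end{abstract}

\maketitle

\section{Introduction}

The dilation theory of Han, Larson, Liu and Liu~\cite{HLLL} represents an operator-valued measure on a Banach space as a compression of a projection-valued measure. When the projection-valued measure is cyclic, the dilation space is a Banach function space, and its order structure can be used to study the original space. Freeman, Hu, Liu and Shen~\cite{FHLS} used this to obtain James-type characterizations of reflexivity and of the absence of $\ell_1$ and $c_0$. For the Radon--Nikod\'ym property they gave a sufficient condition, involving $\sigma$-finite operator-norm variation~\cite[Proposition~5.5]{FHLS}. The purpose of this paper is to characterize that property, first by extreme points and then by the measure itself.

A closed bounded convex set has the \emph{Radon--Nikod\'ym property} (RNP) if each of its nonempty subsets has slices of arbitrarily small diameter. It has the \emph{Krein--Milman property} (KMP) if each of its nonempty closed convex subsets has an extreme point. A Banach space has one of these properties when its unit ball does. Lindenstrauss proved that the RNP implies the KMP, and the converse problem dates from the early 1970s; see~\cite{DU,Bourgin}.

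The converse was proved for dual spaces by Huff and Morris~\cite{HM}, for Banach lattices by Bourgain and Talagrand~\cite{BT}, for preduals of von Neumann algebras by Chu~\cite{Chu} (see also~\cite{Caselles}), and for spaces isomorphic to their squares by Schachermayer~\cite{Sch85}. These theorems use the structure of the whole space and do not apply to its subspaces. For subspaces and subsets, the equivalence is known for strongly regular sets~\cite{Sch87}, in spaces with an unconditional basis~\cite{RW,James}, and in the positive cone of $L_1$~\cite{AD1}. General subsets of $L_1$ are the model for the case that strong regularity does not cover; see~\cite{AD2}. To our knowledge, the problem was open even for subspaces of $L_1[0,1]$.

We use the terminology of~\cite{FHLS}. An \emph{operator-valued measure} (OVM) on $X$ is a strongly countably additive map $\mu\colon\Sigma\to\mathcal B(X)$, always normalized by $\mu(\Omega)=I_X$. A \emph{dilation} is a representation $\mu(E)=SP(E)T$, where $P$ is a projection-valued measure on a Banach space $Z$ and $T\colon X\to Z$, $S\colon Z\to X$ are bounded. It is \emph{cyclic} if the vectors $P(E)u$ span a dense subspace for some $u\in Z$. A vector $\xi\in Z^{**}$ is \emph{normal} if $E\mapsto\xi(P(E)^*f)$ is countably additive for all $f\in Z^*$. The dilation has the \emph{localization property} if for every normal $\xi$ there are sets $E_n\uparrow\Omega$ with $P(E_n)^{**}\xi\in Z$. Cyclic and finitely generated dilations have this property~\cite[Proposition~2.6]{FHLS}. A \emph{KB-space} is a weakly sequentially complete Banach lattice.

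\begin{maintheorem}[Theorem~\ref{thm:kmp} and Corollary~\ref{cor:spaces}]\label{intro:kmp}
Let $X$ be one of the following:
\begin{enumerate}
\item a Banach space which contains no copy of $c_0$ and carries an OVM having a dilation with the localization property;
\item a KB-space;
\item the predual of a von Neumann algebra.
\end{enumerate}
Then a closed bounded convex subset of $X$ has the KMP if and only if it has the RNP. The two properties are therefore equivalent for every closed subspace of $X$. They are also equivalent for every Banach space carrying an OVM with a cyclic dilation, and for every complemented subspace of a Banach lattice.
\end{maintheorem}

Complemented subspaces of Banach lattices form a strictly larger isomorphic class than Banach lattices; see~\cite{dHT}. Theorem~\ref{intro:kmp} does not settle the problem for arbitrary Banach spaces.

The outer scheme of the proof goes back to Bourgain~\cite{Bourgain}, Rosenthal and Wessel~\cite{RW}, and Argyros and Deliyanni~\cite{AD1}. One builds a tree of vectors with large but weakly small increments, and considers the probability measures on its branches whose barycenters converge in norm. These barycenters form a set without extreme points, provided that convergence survives conditioning on a subtree. The obstacle is that two divergent parts may cancel. Unconditionality excludes this in~\cite{RW}, and positivity excludes it in~\cite{AD1}. We have neither. Instead, we dominate the tree by positive functionals and choose its nodes so that the majorants of different subtrees have bounded mutual energy. In $L_1$, this means that their products have bounded integrals. Their minimum is then bounded in $L_2$, so only uniformly integrable parts can cancel.

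The second result describes the RNP through the measure. Recall that an OVM with a cyclic dilation is \emph{boundedly complete} if and only if $X$ contains no copy of $c_0$~\cite[Proposition~4.5]{FHLS}.

\begin{maintheorem}[Theorem~\ref{thm:dual}]\label{intro:dual}
Let $X$ be separable, and let $\mu$ be an OVM on $X$ with a cyclic dilation. The following are equivalent:
\begin{enumerate}
\item $X$ has the RNP.
\item $X$ has the KMP.
\item $\mu$ is boundedly complete and, for every separable norming subspace $Y\subseteq X^*$, there is a countable measurable partition $(A_n)$ of $\Omega$ such that each $\mu(A_n)B_X$ is relatively $\sigma(X,Y)$-compact.
\item $X$ is isomorphic to a complemented subspace of a separable dual space.
\end{enumerate}
Conditions (1), (2) and (4) are equivalent for every separable complemented subspace of a Banach lattice.
\end{maintheorem}

The closest earlier results are two theorems with stronger conclusions for smaller classes. Lewis and Stegall~\cite{LS} showed that an infinite-dimensional complemented subspace of $L_1[0,1]$ with the RNP is isomorphic to $\ell_1$. Talagrand~\cite{Tal} showed that a separable Banach lattice with the RNP is a dual lattice. Our proof uses the duality between Fuglede's modulus and probability measures, due to Ambrosio, Di Marino and Savar\'e~\cite{ADS}.

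Section~2 contains the estimates for normal parts and mutual energy. In Section~3, we construct sets without extreme points and prove Theorem~\ref{intro:kmp}. Section~4 is devoted to Theorem~\ref{intro:dual}. Section~5 gives applications and shows that the RNP, unlike reflexivity, need not pass to a cyclic dilation.

\medskip
\noindent\textbf{Notation.} Banach spaces are regarded as real spaces and as subspaces of their biduals.
\begin{itemize}
\item $B_X$ is the closed unit ball of $X$, and \emph{norming} means $1$-norming.
\item $M_*$ is the predual of a von Neumann algebra $M$, that is, the space of normal functionals. Its self-adjoint part is $M_*^{\mathrm{sa}}$.
\item $f=f^+-f^-$ is the Jordan decomposition of $f\in M_*^{\mathrm{sa}}$, and $\abs f=f^++f^-$.
\end{itemize}

\section{Normal parts and mutual energy}

In this section, $M$ is a von Neumann algebra with a faithful normal state $\rho$. Parts (1) and (2) of Theorem~\ref{intro:kmp} only require $M=L_\infty$, with $\rho$ given by integration.

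For $f\in M^*$ and $a\in M$, let $f^a(k)=f(a^*ka)$, so that $(f^a)^b=f^{ba}$. For a positive functional $\omega$, let $\norm b_\omega=\omega(b^*b)^{1/2}$. For positive $h\in M$, let
\[
\rho_h(k)=\tfrac12\rho(hk+kh)\qquad(k\in M).
\]
The \emph{mutual energy} of positive $h,k\in M$ is $\cE(h,k)=\rho_h(k)=\rho_k(h)$.

Let $\omega\geq0$, $\norm\omega\leq1$ and $\norm a\leq1$. Since $k-a^*ka=(1-a)^*k+a^*k(1-a)$, the Cauchy--Schwarz inequality gives $\norm{\omega-\omega^a}\leq2\norm{1-a}_\omega$. If $\pm f\leq\omega$, then $f=\omega_+-\omega_-$, where $\omega_\pm=(\omega\pm f)/2$ lie between $0$ and $\omega$. Hence
\begin{equation}\label{eq:cs}
\norm{f-f^a}\leq4\norm{1-a}_\omega\qquad\text{whenever }\pm f\leq\omega.
\end{equation}

For every positive $\psi\in M_*$ and $\varepsilon>0$, there are $C>0$ and a positive $\chi\in M_*$ such that
\begin{equation}\label{eq:domination}
\psi\leq C\rho+\chi\qquad\text{and}\qquad\norm\chi<\varepsilon.
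\end{equation}
Indeed, let $\zeta$ be the cyclic and separating vector in the GNS representation of $\rho$. For $b$ in the commutant, the vector functional of $b\zeta$ is at most $\norm b^2\rho$. The vectors $b\zeta$ are dense, so these functionals separate the points of $M$, and their real span is dense in $M_*^{\mathrm{sa}}$. Take $d$ in this span close to $\psi$, and let $\chi=(\psi-d)^+$.

The first lemma says that a majorant of almost minimal norm is close to the modulus.

\begin{lemma}\label{lem:modulus}
Let $f\in M_*^{\mathrm{sa}}$, $\omega\in M^*$ and $0<\varepsilon\leq1$. If $\pm f\leq\omega$ and $\norm\omega\leq\min\{1,\norm f+\varepsilon\}$, then $\norm{\omega-\abs f}\leq6\sqrt\varepsilon$.
\end{lemma}

\begin{proof}
Let $e$ be the support of $f^+$, so that $f^e=f^+$ and $f(2e-1)=\norm f$. With $\omega_\pm$ as above,
\[
\omega_+(1-e)+\omega_-(e)=\tfrac12(\norm\omega-\norm f)\leq\varepsilon.
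\]
Since $f^+=\omega_+^e-\omega_-^e$, we obtain
\[
\norm{\omega_+-f^+}\leq\norm{\omega_+-\omega_+^e}+\norm{\omega_-^e}\leq2\sqrt\varepsilon+\varepsilon.
\]
The same estimate holds for $\omega_--f^-$, with $1-e$ in place of $e$.
\end{proof}

Next, a functional with a small singular part can be cut down to one with a bounded density.

\begin{lemma}\label{lem:cut}
Let $\omega\in M^*$ be positive, with $\dist(\omega,M_*)<\eta^2$. There are a contraction $a\in M$ and a positive $h\in M$ such that $\omega^a=\rho_h$ and $\norm{1-a}_\omega<2\eta$.
\end{lemma}

\begin{proof}
The singular part $\omega_s$ of $\omega$ has norm $\dist(\omega,M_*)$. Every nonzero projection dominates a nonzero projection annihilated by $\omega_s$~\cite[Theorem~III.3.8]{Takesaki}. A maximal orthogonal family of such projections has sum $1$. Hence a suitable finite subsum $p$ satisfies $\omega_s(p)=0$ and $\omega(1-p)<\eta^2$. The functional $\psi=\omega^p$ is normal. By~\eqref{eq:domination}, we have $\psi\leq\theta:=C\rho+\chi$ with $\chi\geq0$ and $\norm\chi<\eta^2$.

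We use the two Radon--Nikod\'ym theorems of Sakai~\cite[\S1.24]{Sakai}. If $0\leq\alpha\leq\beta$ are normal functionals, there are $0\leq b\leq1$ and $0\leq c\leq1$ in $M$ such that $\alpha(k)=\beta(bkb)=\frac12\beta(ck+kc)$ for all $k$. By the first representation, $C\rho=\theta^b$ for some $0\leq b\leq1$. Then $\psi^b\leq C\rho$ and
\[
\norm{1-b}_\psi^2\leq\theta((1-b)^2)\leq\theta(1-b^2)=\norm\chi<\eta^2.
\]
Let $a=bp$. Then $\norm{1-a}_\omega\leq\norm{1-p}_\omega+\norm{1-b}_\psi<2\eta$. Since $0\leq\omega^a=\psi^b\leq C\rho$, the second representation provides $h$.
\end{proof}

The last lemma shows that bounded mutual energy prevents singular parts from cancelling. The letter $p$ ranges over the projections of $M$.

\begin{lemma}\label{lem:energy}
Let $f_n,g_n,\theta\in M_*^{\mathrm{sa}}$, and let $h_n,k_n\in M$ be positive with $\rho(h_n),\rho(k_n)\leq1$. Suppose that, for all $n$,
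\[
\pm f_n\leq\rho_{h_n},\qquad\pm g_n\leq\rho_{k_n},\qquad\cE(h_n,k_n)\leq C,\qquad\norm{f_n+g_n-\theta}\leq\varepsilon.
\]
Then $\limsup_{\rho(p)\to0}\,\sup_n\abs{f_n(p)}\leq2\varepsilon$.
\end{lemma}

\begin{proof}
Fix $N\in\N$ and $n$, and omit the index $n$. Since $\sum_{j}2^j\1_{(2^j,\infty)}(h)\leq2h$, there is $L\in\{2^{N+1},\ldots,2^{2N}\}$ such that the spectral projection $e=\1_{(L,\infty)}(h)$ satisfies $L\rho(e)\leq2/N$. Let $q=1-e$.

The functional $\rho_k$ is positive and has norm at most one. Since $Le\leq h$, we have $\rho_k(e)\leq C/L$. By~\eqref{eq:cs}, $\norm{g-g^q}\leq4(C2^{-N})^{1/2}$. By~\eqref{eq:cs} and~\eqref{eq:domination}, applied to a multiple of $\abs\theta$, the norm $\norm{\theta-\theta^q}$ tends to zero with $\rho(e)$. Therefore
\[
\norm{f-f^q}\leq\norm{g-g^q}+\norm{\theta-\theta^q}+2\varepsilon\leq\gamma_N+2\varepsilon,
\]
where $\gamma_N\to0$ does not depend on $n$. Moreover, $\norm{hq}_\rho^2\leq L\rho(h)\leq L$, so
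\begin{align*}
\abs{f^q(p)}&\leq\rho_h(qpq)=\operatorname{Re}\rho(qp\,hq)\leq\norm{pq}_\rho\norm{hq}_\rho\\
&\leq\bigl(\rho(p)^{1/2}+\rho(e)^{1/2}\bigr)L^{1/2}\leq2^N\rho(p)^{1/2}+(2/N)^{1/2}.
\end{align*}
Let first $\rho(p)\to0$ and then $N\to\infty$.
\end{proof}

\section{Extreme points and operator-valued measures}

\subsection{Sets without extreme points}

The following condition is common to the three classes in Theorem~\ref{intro:kmp}.

\begin{definition}\label{def:determined}
A bounded subset $K$ of a separable Banach space $Z$ is \emph{normally determined} if to each $\varphi\in B_{Z^*}$ one can assign a von Neumann algebra $M_\varphi$, a faithful normal state $\rho_\varphi$ and a bounded operator $R_\varphi\colon Z\to(M_\varphi)_*^{\mathrm{sa}}$ with the following property. For every $\xi$ in the weak-star closure of $K$ in $Z^{**}$, there is $z\in Z$ such that
\[
\varphi(z)=\xi(\varphi)\quad\text{for all $\varphi$ for which $R_\varphi^{**}\xi\in M_\varphi^*$ is normal.}
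\]
\end{definition}

\begin{theorem}\label{thm:construction}
Let $K$ be a nonempty, closed, convex and normally determined subset of a separable Banach space $Z$, and let $\delta>0$. Suppose that every nonempty relatively weakly open subset of $K$ has diameter greater than $2\delta$. Then $K$ contains a nonempty closed convex set without extreme points.
\end{theorem}

\begin{proof}
We first define positive majorants which are preserved by suitable weak limits. We then construct the tree and show that its convergent barycenters form the required set.

For a nonempty finite $\Phi\subseteq B_{Z^*}$, let $M_\Phi=\bigoplus_{\varphi\in\Phi}M_\varphi$, and let $\rho_\Phi$ be the average of the states $\rho_\varphi$. Let $R_\Phi=c_\Phi\bigoplus_{\varphi\in\Phi}R_\varphi$, where $c_\Phi>0$ is chosen so that $\norm{R_\Phi x}\leq1$ on $K$.

\smallskip
\emph{Step 1: the majorants.} In this step, $K$ carries its weak topology. Let $O(\Phi,\varepsilon)$ be the union of the open subsets of $K$ on which $x\mapsto\norm{R_\Phi x}$ oscillates by at most $\varepsilon$. This function is bounded and lower semicontinuous. Hence, for every nonempty open $U$, the set
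\[
\{x\in U:\norm{R_\Phi x}>\sup\nolimits_{y\in U}\norm{R_\Phi y}-\varepsilon\}
\]
is nonempty and open. Thus $O(\Phi,\varepsilon)$ is dense. For $x\in K$, the set $\{y\in K:\norm{y-x}>\delta\}$ is open, and it is dense by hypothesis. We may therefore fix an ultrafilter $\cU_x$ on $K$ containing this set, all the sets $O(\Phi,\varepsilon)$, and all neighborhoods of $x$. Define
\[
w_\Phi(x)=w^*\text{-}\lim_{y,\,\cU_x}\abs{R_\Phi y}\in M_\Phi^*.
\]
Since $y\to x$ weakly along $\cU_x$, we have
\[
\pm R_\Phi x\leq w_\Phi(x)\qquad\text{and}\qquad\norm{w_\Phi(x)}=\lim_{y,\,\cU_x}\norm{R_\Phi y}\leq1.
\]
If $y\in O(\Phi,\varepsilon)$, then $\norm{w_\Phi(y)}\leq\norm{R_\Phi y}+\varepsilon$. By Lemma~\ref{lem:modulus}, $\norm{w_\Phi(y)-\abs{R_\Phi y}}\to0$ along $\cU_x$. Consequently, along $\cU_x$,
\begin{equation}\label{eq:harmonic}
w_\Phi(y)\xrightarrow{w^*}w_\Phi(x)\qquad\text{and}\qquad\dist\bigl(w_\Phi(y),(M_\Phi)_*\bigr)\longrightarrow0.
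\end{equation}

\smallskip
\emph{Step 2: the tree.} Let $(z_j)_{j\geq0}$ be dense in $Z$. We construct a rooted tree with finite levels $\cT_n$, vectors $x_t\in K$ indexed by its nodes, and nonempty finite sets $\Phi_0\subseteq\Phi_1\subseteq\cdots\subseteq B_{Z^*}$. We abbreviate the subscript $\Phi_m$ to $m$ and put $\varepsilon_m=2^{-m}c_m$. Densities and energies in $M_m$ are taken with respect to its state. For $m<n$ and $t\in\cT_n$, we also construct a contraction $a_t^m\in M_m$ and a positive $h_t^m\in M_m$. The following will hold for some constants $C_m>0$.
\begin{enumerate}
\item[(a)] If $t\in\cT_n$, then $x_t$ is within $2^{-n}$ of the convex hull of the vectors at its children. Each child $s$ satisfies $\norm{x_s-x_t}>\delta$ and $\abs{\varphi(x_s-x_t)}\leq2^{-n}$ for all $\varphi\in\Phi_n$.
\item[(b)] If $u\in K_n:=\conv\{x_t:t\in\cT_n\}$ and $j\leq n$, then
\[
\norm{u-z_j}\leq\max_{\varphi\in\Phi_n}\abs{\varphi(u-z_j)}+2^{-n}.
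\]
\item[(c)] If $m<n$ and $t\in\cT_n$, then $w_m(x_t)^{a_t^m}=\rho_{h_t^m}$ and $\norm{1-a_t^m}_{w_m(x_t)}<\varepsilon_m$.
\item[(d)] If $m<n$ and $s,t\in\cT_n$ have different ancestors in $\cT_{m+1}$, then $\cE(h_s^m,h_t^m)<C_m$.
\end{enumerate}
Here a node counts as its own ancestor.

Place any point of $K$ at the root. Suppose that $\cT_n$ has been constructed. Since $K_n$ is compact, we can choose $\Phi_n$ satisfying (b). We now give children to the nodes of $\cT_n$, one node a time. Throughout, we maintain the inequalities in (d), for $m<n$, among all current leaves, whether they lie at level $n$ or $n+1$.

Let $t\in\cT_n$ be the next node. Fix $m<n$, omit $m$ from the notation, and let $\eta>0$. By~\eqref{eq:harmonic}, for all $y$ in a member of $\cU_{x_t}$, the functional $w(y)^{a_t}$ is at distance less than $\eta^2$ from $M_*$. Lemma~\ref{lem:cut} gives a contraction $b$ and a positive $h$ such that $a=ba_t$ satisfies
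\[
w(y)^a=\rho_h,\qquad\norm{1-a}_{w(y)}\leq\norm{1-a_t}_{w(y)}+2\eta,\qquad\norm{w(y)^a-w(y)^{a_t}}\leq4\eta.
\]
In particular, for every current leaf $s$,
\[
\cE(h,h_s)\leq w(y)^{a_t}(h_s)+4\eta\norm{h_s}.
\]
By~\eqref{eq:harmonic} and (c), along $\cU_{x_t}$ we have
\[
\norm{1-a_t}_{w(y)}\to\norm{1-a_t}_{w(x_t)}<\varepsilon_m\qquad\text{and}\qquad w(y)^{a_t}(h_s)\to\cE(h_t,h_s).
\]
The inequalities to be preserved are strict and finite in number. Hence, if $\eta$ is small enough, they hold for $(y,a,h)$ in place of $(x_t,a_t,h_t)$, for all $y$ in a member of $\cU_{x_t}$. No inequality is required between two children of $t$, since they have the same ancestor in $\cT_{m+1}$. For the new index $m=n$, condition (c) follows on a member of $\cU_{x_t}$ by applying Lemma~\ref{lem:cut} directly to $w_n(y)$.

Intersect these members of $\cU_{x_t}$ with those expressing the second sentence of (a). The point $x_t$ lies in the weak closure of the intersection. By Mazur's theorem, finitely many of its points can be taken as the children of $t$ so that (a) holds. Once all of $\cT_{n+1}$ has been chosen, take $C_n>0$ larger than all the numbers $\cE(h_s^n,h_t^n)$ with $s,t\in\cT_{n+1}$. This completes the induction.

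\smallskip
\emph{Step 3: the convex set.} We use the following consequence of (b):
\begin{equation}\label{eq:test}
y_n\in K_n,\quad z\in Z,\quad\max_{\varphi\in\Phi_n}\abs{\varphi(y_n-z)}\to0\quad\Longrightarrow\quad\norm{y_n-z}\to0.
\end{equation}
Indeed, (b) gives $\limsup_n\norm{y_n-z_j}\leq\norm{z-z_j}$ for every $j$.

Let $\Delta$ be the compact space of infinite branches, and identify a node with the clopen set of branches through it. For a Borel probability measure $\nu$ on $\Delta$, let
\[
u_n(\nu)=\sum_{t\in\cT_n}\nu(t)x_t\in K_n.
\]
By (a),
\begin{equation}\label{eq:tail}
\abs{\varphi(u_l(\nu)-u_n(\nu))}\leq2^{1-n}\qquad(\varphi\in\Phi_n,\ l\geq n).
\end{equation}
Define
\[
D=\{x\in Z:\norm{u_n(\nu)-x}\to0\text{ for some }\nu\}.
\]
This is a convex subset of $K$. If the convex coefficients in (a) are used as transition probabilities, the resulting measure satisfies $\norm{u_{n+1}(\nu)-u_n(\nu)}\leq2^{-n}$. Thus $D\neq\varnothing$. Suppose that $y_i=\lim_nu_n(\nu_i)$ and $y_i\to x$. We may assume that $\nu_i\to\nu$ weak-star. Then~\eqref{eq:tail} gives $\abs{\varphi(u_n(\nu)-x)}\leq2^{1-n}$ for $\varphi\in\Phi_n$, and $x\in D$ by~\eqref{eq:test}. Hence $D$ is closed.

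\smallskip
\emph{Step 4: convergence passes to subtrees.} Suppose that $u_n(\nu)\to x$ in norm. Let $t\in\cT_l$ satisfy $\nu(t)>0$, and let $\nu_t$ be $\nu$ conditioned on $t$. We claim that $(u_n(\nu_t))$ converges in norm.

Let $\xi\in Z^{**}$ be a weak-star cluster point of this sequence. Fix $m\geq l$. For $n>m$, define
\[
f_n=\sum_s\nu(s)(R_mx_s)^{a_s^m}\qquad\text{and}\qquad h_n=\sum_s\nu(s)h_s^m,
\]
where the sums run over the descendants of $t$ in $\cT_n$. Define $g_n$ and $k_n$ by the same sums over the other nodes of $\cT_n$. By (c) and (d),
\[
\pm f_n\leq\rho_{h_n},\qquad\pm g_n\leq\rho_{k_n},\qquad\cE(h_n,k_n)\leq C_m,
\]
and both majorants have norm at most one. By~\eqref{eq:cs} and (c),
\[
\norm{f_n-\nu(t)R_mu_n(\nu_t)}\leq4\varepsilon_m\qquad\text{and}\qquad\norm{f_n+g_n-R_mu_n(\nu)}\leq4\varepsilon_m.
\]
After finitely many $n$ are omitted, Lemma~\ref{lem:energy} applies with $\theta=R_mx$ and $\varepsilon=5\varepsilon_m$. It follows that
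\[
\nu(t)\limsup_{\rho_m(p)\to0}\abs{(R_m^{**}\xi)(p)}\leq14\varepsilon_m.
\]
Let $\varphi\in\Phi_m$. Restricting to projections of $M_\varphi$ and dividing by $c_m$, we obtain
\[
\nu(t)\limsup_{\rho_\varphi(p)\to0}\abs{(R_\varphi^{**}\xi)(p)}\leq14\cdot2^{-m}.
\]
For $\varphi\in\bigcup_m\Phi_m$, this holds for all large $m$, so the upper limit is zero. Thus $R_\varphi^{**}\xi$ is completely additive on projections, and hence normal~\cite[Corollary~III.3.11]{Takesaki}. Definition~\ref{def:determined} gives $z\in Z$ which agrees with $\xi$ on $\bigcup_m\Phi_m$. By~\eqref{eq:tail} and~\eqref{eq:test}, $u_n(\nu_t)\to z$ in norm.

\smallskip
\emph{Step 5: conclusion.} Suppose that $x=\lim_nu_n(\nu)$ is an extreme point of $D$. By Step~4, $y_t=\lim_nu_n(\nu_t)$ exists and belongs to $D$ whenever $\nu(t)>0$. At each level, $x=\sum_t\nu(t)y_t$. Therefore all the vectors $y_t$ equal $x$. Choose a branch $(t_n)$ with $t_n\in\cT_n$ and $\nu(t_n)>0$. Since $u_n(\nu_{t_n})=x_{t_n}$, equation~\eqref{eq:tail} gives $\abs{\varphi(x_{t_n}-x)}\leq2^{1-n}$ for $\varphi\in\Phi_n$. By~\eqref{eq:test}, $x_{t_n}\to x$ in norm. This contradicts $\norm{x_{t_{n+1}}-x_{t_n}}>\delta$.
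\end{proof}

\subsection{Equivalence of the two properties}

Let $\mu$ be an OVM on $X$. For $\xi\in X^{**}$ and $f\in X^*$, the set function $\lambda_{\xi,f}(E)=\xi(\mu(E)^*f)$ is bounded and finitely additive. Following~\cite[Section~2]{FHLS}, define $Q_\mu\xi\in X^{**}$ by letting $(Q_\mu\xi)(f)$ be the value at $\Omega$ of the countably additive part of $\lambda_{\xi,f}$. If $\mu$ has a dilation with the localization property and $X$ contains no copy of $c_0$, then
\begin{equation}\label{eq:normalpart}
Q_\mu(X^{**})=X
\end{equation}
by~\cite[Remark~4.6 and the proof of Proposition~4.5]{FHLS}.

\begin{theorem}\label{thm:kmp}
Let $X$ belong to one of the classes (1), (2), (3) in Theorem~\ref{intro:kmp}. Every closed bounded convex set $C\subseteq X$ with the KMP has the RNP.
\end{theorem}

\begin{proof}
The RNP is determined by separable closed convex subsets~\cite{Bourgin}, so we may assume that $C$ is separable. Let $X_0$ be its closed linear span. We first show that $C$ is normally determined in a separable subspace $Z\supseteq X_0$.

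\emph{Case (1).} Let $X_1$ be the closed span of $\{\mu(E)x:E\in\Sigma,\ x\in X_0\}$. Ranges of countably additive vector measures are relatively weakly compact, and $X_0$ is separable. Thus $X_1$ is weakly compactly generated. By the theorem of Amir and Lindenstrauss~\cite{AL}, there is a bounded projection $\pi$ of $X_1$ onto a separable subspace $Z\supseteq X_0$.

For $\varphi\in B_{Z^*}$, let $f\in X^*$ extend $\varphi\circ\pi$, and let $R_\varphi z$ be the scalar measure $f(\mu(\cdot)z)$. This operator is bounded for the variation norm. Its range is separable, so it lies in $L_1(\lambda_\varphi)$ for a probability measure $\lambda_\varphi$. Take $M_\varphi=L_\infty(\lambda_\varphi)$.

Let $\xi$ belong to the weak-star closure of $C$. By~\eqref{eq:normalpart}, $x=Q_\mu\xi$ belongs to $X$. If $g\in X^*$ annihilates $X_1$, then $\lambda_{\xi,g}=0$, and so $g(x)=0$. Hence $x\in X_1$, and we can put $z=\pi x$. Since $(R_\varphi^{**}\xi)(\1_E)=\lambda_{\xi,f}(E)$, normality of $R_\varphi^{**}\xi$ makes $\lambda_{\xi,f}$ countably additive. In that case,
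\[
\varphi(z)=f(x)=\lambda_{\xi,f}(\Omega)=\xi(\varphi).
\]

\emph{Case (2).} The closed sublattice generated by $C$ is a separable KB-space. It is order continuous and has a weak unit. It can therefore be represented as a K\"othe function space between $L_\infty$ and $L_1$ over a probability space~\cite[Theorem~1.b.14]{LT}. Multiplication by characteristic functions is a cyclic projection-valued measure, so Case~(1) applies.

\emph{Case (3).} Let $X=M_*$ and $Z=X_0$. Let $e$ be the supremum of the left and right supports of a dense sequence in $Z$. Then $eMe$ has a faithful normal state. Restricting to $eMe$ and taking self-adjoint real and imaginary parts gives an isomorphic embedding $R\colon Z\to(eMe\oplus eMe)_*^{\mathrm{sa}}$. Put $R_\varphi=R$ for all $\varphi$. If $R^{**}\xi$ is normal, then $\xi\in Z$, and we take $z=\xi$. Otherwise any $z$ will do.

Now suppose that $C$ has the KMP. A subset of a normally determined set is normally determined. By Theorem~\ref{thm:construction}, every nonempty closed convex subset of $C$ has nonempty relatively weakly open subsets of arbitrarily small diameter. By Bourgain's lemma, each such open set contains a convex combination of slices; see~\cite{GGMS}. Thus $C$ is \emph{strongly regular}: each of its nonempty convex subsets has convex combinations of slices of arbitrarily small diameter. Schachermayer's theorem~\cite{Sch87} states that a strongly regular closed bounded convex set with the KMP has the RNP.
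\end{proof}

To pass from KB-spaces to arbitrary lattices, we use a theorem of Ghoussoub and Johnson~\cite{GJ}; see also~\cite[Theorem~4.63]{AB}. It states that an operator from a Banach lattice into a space containing no copy of $c_0$ factors through a KB-space.

\begin{corollary}\label{cor:spaces}
The KMP and the RNP are equivalent for every Banach space carrying an OVM which has a dilation with the localization property. They are also equivalent for every complemented subspace of a Banach lattice.
\end{corollary}

\begin{proof}
A space with the KMP contains no copy of $c_0$. The first assertion therefore follows from Case~(1). For the second, factoring the projection through a KB-space shows that the space embeds complementably into a KB-space. Apply Case~(2).
\end{proof}

\section{Cyclic dilations and separable dual spaces}

We next relate the RNP to compactness of the values of an OVM.

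\subsection{Localization of the synthesis operator}

Let $L$ be a compact metric space with a finite Borel measure $\lambda$. We give the space $\mathcal M(L)$ of signed measures its weak-star topology. The \emph{modulus} of a set $\Gamma$ of positive measures is
\[
\operatorname{Mod}_2(\Gamma)=\inf\Bigl\{\int r^2\,d\lambda:r\geq0\text{ Borel},\ \int r\,d\sigma\geq1\text{ for all }\sigma\in\Gamma\Bigr\}.
\]
We need the following part of the duality theorem in~\cite[Section~5]{ADS}. If $\Gamma$ is a bounded analytic set of nonzero positive measures and $\operatorname{Mod}_2(\Gamma)>0$, then there is a probability measure $\pi$ concentrated on $\Gamma$ such that $\int\sigma\,d\pi(\sigma)$ has a density in $L_2(\lambda)$.

\begin{proposition}\label{prop:localization}
Let $Z$ be a separable KB K\"othe function space over a probability space $(\Omega,\Sigma,\lambda)$, with $L_\infty\subseteq Z\subseteq L_1$. Let $X$ be a separable space with the RNP, let $S\colon Z\to X$ be bounded, and let $Y\subseteq X^*$ be separable and norming. There is a countable measurable partition $(A_n)$ of $\Omega$ such that each $S(\1_{A_n}B_Z)$ is relatively $\sigma(X,Y)$-compact.
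\end{proposition}

\begin{proof}
We extend $S$ to a compact set of measures, and then show that the measures sent outside $X$ form a set of modulus zero.

Let $(y_j)$ be dense in $Y$. By order continuity, $S^*y_j$ is integration against a measurable function $g_j$. Since $Z$ is a KB-space, it has the Fatou property, and $B_Z$ is closed in the separable space $L_1(\lambda)$. Hence there are $\psi_j\in L_\infty(\lambda)$ such that
\begin{equation}\label{eq:ball}
B_Z=\Bigl\{f\in L_1(\lambda):\int f\psi_j\,d\lambda\leq1\text{ for all }j\Bigr\}.
\end{equation}
Map $\Omega$ into $\R^{\N}$ by the functions $g_j$ and $\psi_j$, together with the characteristic functions of a countable dense family in the measure algebra. Every measurable function agrees a.e.\ with a Borel function of this map. We may thus assume that $\lambda$ is a Borel measure on $\Omega=\R^{\N}$, and that the $g_j$ and $\psi_j$ are continuous. By tightness and exhaustion, it suffices to prove the following: every compact $L\subseteq\Omega$ contains compact sets $A$, with $\lambda(L\setminus A)$ arbitrarily small, for which $S(\1_AB_Z)$ is relatively $\sigma(X,Y)$-compact.

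Let $H$ be the closure of $\{f\lambda:f\in\1_LB_Z\}$ in $\mathcal M(L)$. This set is compact, metrizable and convex. By~\eqref{eq:ball}, every absolutely continuous member of $H$ has its density in $B_Z$. Regard $X$ isometrically as a subspace of $Y^*$. The formula
\[
(\widehat S\sigma)(y_j)=\int_Lg_j\,d\sigma
\]
extends $S$ to a weak-star continuous map $\widehat S\colon H\to\norm SB_{Y^*}$. Since $X$ is separable, the distance to $X$ is a weak-star Borel function on $Y^*$. Hence
\[
G=\{\sigma\in H:\widehat S\sigma\notin X\}
\]
is a Borel set, and it does not contain $0$. The map $\sigma\mapsto\abs\sigma$ is Borel, so $\Gamma=\{\abs\sigma:\sigma\in G\}$ is analytic.

Suppose that $\operatorname{Mod}_2(\Gamma)>0$. By the duality theorem and the Jankov--von Neumann selection theorem, there is a Borel probability measure $\pi$ on $G$ with $\int\abs\sigma\,d\pi(\sigma)\ll\lambda$. For a Borel set $E\subseteq G$, the measure $\int_E\sigma\,d\pi(\sigma)$ is absolutely continuous and belongs to $\pi(E)H$. Its density $f_E$ therefore satisfies $\norm{f_E}_Z\leq\pi(E)$. Thus $E\mapsto Sf_E$ is an $X$-valued measure with $\norm{Sf_E}\leq\norm S\pi(E)$. By the RNP, it has a Bochner density $v\colon G\to X$. For every $E$ and $j$,
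\[
\int_Ey_j(v(\sigma))\,d\pi(\sigma)=\int g_jf_E\,d\lambda=\int_E(\widehat S\sigma)(y_j)\,d\pi(\sigma).
\]
Hence $\widehat S\sigma=v(\sigma)\in X$ for $\pi$-almost every $\sigma$, contrary to the definition of $G$. We conclude that $\operatorname{Mod}_2(\Gamma)=0$.

Choose $B>\sup_{\sigma\in H}\norm\sigma$. Given $\varepsilon>0$, choose $r$ admissible for $\Gamma$ with $\int r^2\,d\lambda<\varepsilon/B^2$. There is a compact set $A\subseteq\{r\leq1/B\}$ with $\lambda(L\setminus A)<\varepsilon$. If $\sigma\in H$ is supported by $A$, then $\int r\,d\abs\sigma<1$, so $\sigma\notin G$. Consequently, $\widehat S(H\cap\mathcal M(A))$ is a $\sigma(X,Y)$-compact subset of $X$. It contains $S(\1_AB_Z)$.
\end{proof}

\subsection{Factorization through a separable dual}

The local pieces can be combined by a weak-star version of the Davis--Figiel--Johnson--Pe\l czy\'nski construction~\cite{DFJP}.

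\begin{proposition}\label{prop:factorization}
Let $X$ be a separable space containing no copy of $c_0$, and let $Y\subseteq X^*$ be norming. Let $U,U_n\colon V\to X$ be bounded operators between Banach spaces, with $Uv=\sum_nU_nv$ unconditionally for every $v\in V$. If each $U_nB_V$ is relatively $\sigma(X,Y)$-compact, then $U$ factors through a separable dual space.
\end{proposition}

\begin{proof}
Let $H_n\subseteq X\subseteq Y^*$ be the $\sigma(X,Y)$-closure of $U_nB_V$. For $n,k\geq1$, let $p_{n,k}$ be the gauge of the weak-star compact set $2^kH_n+2^{-k}B_{Y^*}$. It is an equivalent, weak-star lower semicontinuous norm on $Y^*$. Let $W$ consist of the sequences $(\xi_n)$ in $Y^*$ for which
\[
\norm{(\xi_n)}_W=\sup_{F\text{ finite}}\Bigl\lVert\sum_{n\in F}\xi_n\Bigr\rVert+\sum_{n,k}2^{-n}p_{n,k}(\xi_n)<\infty.
\]
The unit ball of $W$ is a closed subset of the compact product $(B_{Y^*},w^*)^{\N}$. A normed space whose ball is compact in a Hausdorff locally convex topology is a dual Banach space~\cite{Ng}. Thus $W$ is a dual space.

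If $(\xi_n)\in W$, then $\dist(\xi_n,X)\leq2^{-k}p_{n,k}(\xi_n)\to0$ as $k\to\infty$, so $\xi_n\in X$. The series $\sum_n\xi_n$ has bounded finite subsums, and it converges unconditionally by the Bessaga--Pe\l czy\'nski theorem. The space of unconditionally convergent series in $X$ is separable, as is each $(X,2^{-n}p_{n,k})$. Since $W$ embeds in the $\ell_1$-sum of these spaces, it is separable.

For $v\in B_V$, we have $p_{n,k}(U_nv)\leq2^{-k}$. Together with the uniform boundedness principle, this shows that $v\mapsto(U_nv)$ is bounded from $V$ to $W$. Its composition with the contraction $(\xi_n)\mapsto\sum_n\xi_n$ is $U$.
\end{proof}

\begin{theorem}\label{thm:dual}
If $X$ is separable and $\mu$ is an OVM on $X$ with a cyclic dilation, then conditions (1)--(4) of Theorem~\ref{intro:dual} are equivalent. If $X$ is a separable complemented subspace of a Banach lattice, then conditions (1), (2) and (4) are equivalent.
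\end{theorem}

\begin{proof}
Conditions (1) and (2) are equivalent by Corollary~\ref{cor:spaces}. Assume (1). Then $X$ contains no copy of $c_0$, so $\mu$ is boundedly complete. By~\cite[Proposition~4.9 and the proof of Theorem~4.12]{FHLS}, we have $\mu(E)=S\1_ET$ on a KB-space $Z=L_1(m)$, where $m$ is a vector measure. With respect to a normalized Rybakov control measure, $L_\infty\subseteq Z\subseteq L_1$. Choose a countably generated sub-$\sigma$-algebra for which a dense sequence in $TX$ is measurable. The functions in $Z$ which are measurable for it form a separable KB K\"othe space containing $TX$. Proposition~\ref{prop:localization} now gives (3).

Assume (3). Since $X$ is separable, a separable norming subspace $Y$ exists. Proposition~\ref{prop:factorization}, with $U_n=\mu(A_n)$, factors $I_X$ through a separable dual space. This is (4). Finally, (4) implies (1), because separable dual spaces have the RNP~\cite{DU}.

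Now let $X$ be a separable complemented subspace of a Banach lattice. Each of (1), (2) and (4) excludes $c_0$. By the Ghoussoub--Johnson theorem, $X$ is then isomorphic to a complemented subspace of a KB-space, and hence of a separable closed sublattice. Represent this sublattice as a K\"othe space. Compressing its multiplication measure gives an OVM on $X$ with a cyclic dilation, so the first part applies.
\end{proof}

\section{Examples}

We begin with classes of spaces covered by Theorem~\ref{thm:kmp}.

\begin{example}[Subspaces of $L_1$ and local unconditional structure]
Every closed subspace of $L_1$ without the RNP contains a nonempty closed bounded convex set with no extreme point. For instance, let $\Lambda$ be a set of characters of a compact metrizable abelian group $G$. Lust-Piquard~\cite{LP} proved that $L^1_\Lambda(G)$ has the RNP exactly when $\Lambda$ is a Riesz set, meaning that every measure with spectrum in $\Lambda$ is absolutely continuous. Hence $L^1_\Lambda(G)$ has the KMP if and only if $\Lambda$ is a Riesz set.

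If $X$ has Gordon--Lewis local unconditional structure, then $X^{**}$ is complemented in a Banach lattice~\cite{FJT}. If $X$ also has finite cotype, then $X^{**}$ contains no copy of $c_0$ and therefore embeds in a KB-space. The two properties are thus equivalent for all closed subspaces of such spaces.
\end{example}

\begin{example}[Complementation is needed in Theorem~\ref{intro:dual}]
Johnson and Lindenstrauss~\cite{JL} constructed separable $\mathcal L_1$-spaces with the RNP which do not embed in a separable dual space. These spaces embed in $L_1[0,1]$. Thus the equivalence of (1) and (4), unlike that of (1) and (2), does not extend to all separable subspaces of KB-spaces.
\end{example}

Reflexivity and the absence of $c_0$ or $\ell_1$ can each be preserved in a cyclic dilation~\cite[Theorem~4.12]{FHLS}. The last example, modelled on the constructions in~\cite[Section~5]{FHLS}, shows that the RNP cannot.

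\begin{example}[No cyclic dilation with the RNP]
Let $q$ be a bounded surjection of $\ell_1$ onto the mean-zero functions in $L_1[0,1]$. On $\Omega=[0,1]\sqcup\N$, define
\[
\mu(A\sqcup B)x=\Bigl(\int_Aqx\Bigr)e_1+\1_Bx\qquad(x\in\ell_1).
\]
The maps $x\mapsto(qx,x)$ and $(h,z)\mapsto(\int_0^1h)e_1+z$ give a cyclic dilation on $L_1[0,1]\oplus\ell_1$.

Let $(Z,P,S,T)$ be any cyclic dilation of $\mu$, and let $V$ be the closed span of the vectors $P(A)Tx$ with $A\subseteq[0,1]$. For $z\in V$, let $Rz$ be the measure $A\mapsto e_1^*(SP(A)z)$ on $[0,1]$. Then $R$ is bounded for the variation norm, and $RP(A)Tx$ has density $\1_Aqx$. Hence $R$ maps $V$ onto $L_1[0,1]$. Its kernel is $P$-invariant, so it is complemented by~\cite[Lemma~2.5]{FHLS}. Therefore $Z$ contains a copy of $L_1[0,1]$ and fails the RNP, although $\ell_1$ has it.

This example concerns a fixed measure. We do not know whether the separable dual space in Theorem~\ref{intro:dual} can always be chosen to be a Banach lattice.
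\end{example}

\end{document}
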